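\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assu}[thm]{Assumption}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\title{Curves of small gonality on a very general Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Mathematics Subject Classification (2020)}: 14H40, 14H51, 14K12.}

\begin{document}
\begin{abstract}
Let $C$ be a very general complex curve of genus $g\ge4$. We show that an irreducible curve $D\subset J(C)$ such that
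$$\operatorname{gon}(D)\le g+1-\sqrt g$$
is a translate of a multiple of the Abel--Jacobi curve. This classifies the curves of least gonality on $J(C)$, and shows that the gonality of all other curves is asymptotically at least twice as large.

We also give applications to the subvarieties of $J(C)$ and to the symmetric products of $C$.
\end{abstract}
\maketitle

\section{Introduction}
Let $C$ be a very general complex curve of genus $g$ and let $J$ be its Jacobian. For an integer $n\ne0$, let $nC$ be the image of the Abel--Jacobi curve under multiplication by $n$. It is birational to $C$, so its gonality is
$$\ga:=\left\lfloor\frac{g+3}2\right\rfloor .$$
One expects every other curve of $J$ to be more complicated. For the geometric genus, results of this kind are due to Bardelli and Pirola \cite{BaPi} and to Marcucci \cite{Mc}, who showed that $J$ contains no curve of genus $h$ with $g<h<2g-2$.

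The corresponding problem for the gonality goes back to Pirola's theorem that a very general abelian variety of dimension $\ge3$ contains no hyperelliptic curve \cite{Pi}. Voisin \cite{Vo} proved that the least gonality of a curve on a very general abelian variety tends to infinity with the dimension, and Martin \cite{Ma} gave a linear lower bound (see \cite{CM} for a survey). These bounds do not apply to Jacobians. For the symmetric products $C^{(k)}$ with $k\le4$, Bastianelli and Picco determined the covering gonality and, for large enough genus, the covering families of curves that attain it (\cite{Ba}, \cite{BP1}, \cite{BP2}).

We solve the problem for all curves of $J$, in a range which is almost twice the gonality of $C$. Denote by $d(g)$ the largest integer $d<g$ such that $(g-d+1)(g-d+2)>g$. For $g\ge4$ one has $d(g)\ge\lfloor g+1-\sqrt g\rfloor$.

\begin{thm}\label{main}
Let $C$ be a very general curve of genus $g\ge4$ and let $D\subset J$ be an irreducible curve of gonality $\le d(g)$. Then $D$ is a translate of $nC$ for some integer $n\ne0$.
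\end{thm}

In particular we obtain the curves of least gonality, together with a gap:

\begin{thm}\label{main2}
Let $C$ be a very general curve of genus $g\ge4$.
\begin{enumerate}
\item Every irreducible curve of $J$ has gonality $\ge\ga$, and equality holds exactly for the translates of the curves $nC$;
\item $J$ contains no irreducible curve of gonality $d$ with $\ga<d\le d(g)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{main3}
Let $C$ be a very general curve of genus $g\ge4$ and let $X\subseteq J$ be an irreducible subvariety of dimension $\ge2$.
\begin{enumerate}
\item If the covering gonality of $X$ is $\le d(g)$, then $X=nC+X'$ for some $n\ne0$ and some subvariety $X'$;
\item the connecting gonality of $X$ is $>d(g)$.
\end{enumerate}
In particular, for every $2\le k\le g$ the symmetric product $C^{(k)}$ has covering gonality $\ga$ and connecting gonality $>d(g)$.
\end{thm}

The three theorems are proven in \S\ref{proofs}. The work is done in \S\ref{systems}, where we let a curve of $J$ with a pencil vary with the moduli of $C$, and study two objects:

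1) the wedge products of the $1$-forms of $J$ that extend to first order along Schiffer variations of $C$, whose traces along the pencil vanish;

2) the base divisor $Z\subset C$ of the $1$-forms that vanish on the tangent lines at the points of a general member of the pencil.

The wedge products are the adjoint forms of Collino and Pirola \cite{CP}. We show that the vanishing of their traces makes a certain period map isotropic. The Ax--Schanuel theorem then forces the points of a member of the pencil to be combinations of points of $Z$. The idea of controlling the rank of a period map in this way comes from the work of Andr\'e, Corvaja and Zannier \cite{ACZ} and of Gao \cite{Gao} on Betti maps.

The bound in Theorem \ref{main2}, (1) is sharp. We do not claim that $d(g)$ is the best possible threshold in Theorem \ref{main}.

\bigskip
{\bf Notation and conventions.} The ground field is $\C$. A curve is {\em very general} if its moduli point lies on no proper closed subvariety of $M_g$ defined over $\overline\Q$. The gonality of an irreducible curve is that of its normalization. The {\em covering} (resp.\ {\em connecting}) {\em gonality} of a variety is the least gonality of an irreducible curve through one general point (resp.\ two general points).

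For a curve $C$ we set $V:=H^0(K_C)$, $W:=V^\vee=T_0J$ and $H:=H^1(C,\C)$. Values of forms at points are taken in local coordinates, and $v(p)\in W$ is the evaluation at $p\in C$. For a family of curves we use the same letters for the corresponding bundles, and we write $\cJ$ for the relative Jacobian and $\nabla$ for the Gauss--Manin connection.

\section{Auxiliary results}
In \S\ref{schiffer} and \S\ref{monodromy} we consider a family of smooth curves of genus $g\ge4$ over a smooth irreducible variety $Y$, with everywhere surjective Kodaira--Spencer map. We denote by $\Si$ a finite set of disjoint sections.

\subsection{Schiffer variations}\label{schiffer}
For a meromorphic $1$-form $\alpha$ on a fibre $C$ and for $\eta\in V$, set
$$\langle\alpha,\eta\rangle:=\sum_{p\in C}\Res_p\Big(\alpha\cdot\int_p\eta\Big),$$
where $\int_p\eta$ is the local primitive of $\eta$ vanishing at $p$. This number is zero if $\alpha$ is exact or has only simple poles. Thus $\eta$ defines a linear form on $H^1(C\setminus\Si,\C)$. Its restriction to $H$ is the cup product with $\eta$, up to a nonzero constant.

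Let $q\in C=C_y$ and let $w$ be a coordinate centred at $q$. A {\em Schiffer vector at $q$} is any $\xi\in T_yY$ inducing the first order deformation obtained by regluing a disc around $q$ via $w^*=w+\varepsilon/w$. We identify $H^0(2K_C)$ with $H^1(T_C)^\vee$ in such a way that $Q(\xi)=Q(q)$. The Schiffer vectors at general points span $T_yY$.

The deformation along $\xi$ comes with a trivialization over $C\setminus\{q\}$. So, if $q\notin\Si$, every section $p\in\Si$ has a velocity $\dot p(\xi)\in T_pC$.

\begin{lem}\label{variation}
Let $\alpha$ be a holomorphic family of meromorphic $1$-forms with poles on $\Si$, let $\xi$ be a Schiffer vector at $q\notin\Si$ and let $\eta\in V$.
\begin{enumerate}
\item If the poles of $\alpha$ are simple, with residues $c_p$, then
$$\langle\nabla_\xi\alpha,\eta\rangle=\sum_{p\in\Si}c_p\,\dot p(\xi)\,\eta(p)-\alpha(q)\eta(q);$$
\item if the poles of $\alpha$ are bounded by a divisor $Z=\sum_{p\in\Si}m_pp$ and $\eta$ vanishes on $Z$, then $\langle\nabla_\xi\alpha,\eta\rangle=-\alpha(q)\eta(q)$;
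\item as $\xi$ varies among the Schiffer vectors at general points, the vectors $(\dot p(\xi))_{p\in\Si}$ span $\bigoplus_{p\in\Si}T_pC$.
\end{enumerate}
\end{lem}
\begin{proof}
The class $\nabla_\xi\alpha$ is represented by the derivative $\dot\alpha$ taken in the trivialization. Near $q$ write $\alpha=dB_\varepsilon(w^*)$. Then $\dot\alpha$ has principal part $-\alpha(q)\,dw/w^2$, so $q$ contributes $-\alpha(q)\eta(q)$ to $\langle\dot\alpha,\eta\rangle$.

In case (1), the coefficient of the double pole of $\dot\alpha$ at $p$ is $c_p\dot p(\xi)$. In case (2), $\dot\alpha$ has a pole of order $\le m_p+1$ at $p$, while $\int_p\eta$ vanishes to order $\ge m_p+1$. This gives both formulas.

For (3), take many general points $q_i$, and Schiffer vectors $\xi_i$ at $q_i$ lying in a fixed complement of the kernel of the Kodaira--Spencer map. There is a meromorphic vector field $X$ with prescribed values on $\Si$ and with only simple poles, located at the $q_i$. Let $c_iw^{-1}\partial_w$ be its principal parts. Then $\sum c_i\xi_i=0$, and the corresponding trivialization over $C\setminus\{q_i\}_i$ differs from the constant one by $\pm X$. Hence $\sum c_i\dot p(\xi_i)=\pm X(p)$ for all $p\in\Si$.
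\end{proof}

Let $x$ be a section of $\cJ$. Locally on $Y$, represent $x$ by a divisor supported on disjoint sections. Choose a family $\omega$ of forms with simple poles having this residue divisor, and define
$$\delta x\colon T_yY\to W,\qquad \delta x(\zeta)(\eta):=\langle\nabla_\zeta\omega,\eta\rangle .$$
Two choices of $\omega$ differ by a logarithmic differential, whose periods are constant, plus a family of holomorphic forms. So Lemma \ref{variation} has the following consequences.
\begin{itemize}
\item If $\xi$ is a Schiffer vector at $q$, then $\delta x(\xi)$ is well defined modulo $v(q)$.
\item If $\zeta$ has zero Kodaira--Spencer class, then $\delta x(\zeta)$ is the usual derivative of $x$.
\end{itemize}
Both are additive in $x$, hence they make sense for $x\in\cJ(Y)\otimes\Q$.

\subsection{Monodromy and the Ax--Schanuel theorem}\label{monodromy}
Let $N$ be a group of divisors of degree $0$ supported on $\Si$, and let $N_0\subseteq N$ consist of those that are torsion in $\cJ(Y)$. Let $\cE$ be the flat bundle of the classes in $H^1(C\setminus\Si,\C)$ whose residue divisor lies in $N_\C:=N\otimes\C$. It has rank $2g+\rk N$ and regular singularities.

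The monodromy of $\cE$ preserves residues, and it fixes the classes of the logarithmic differentials given by $N_0$. Hence it is contained in
$$G:=\Sp(H)\ltimes\Hom\big((N/N_0)_\C,H\big).$$

\begin{prop}\label{big}
Let $Y'\subseteq Y$ be an irreducible subvariety through a very general point of $Y$, on which the moduli map is not constant. Then the monodromy of $\cE$ over the smooth part of $Y'$ is Zariski dense in $G$.
\end{prop}
\begin{proof}
This is standard, see \cite{An}. The generic Mumford--Tate group of $H$ on $Y'$ is the full group of symplectic similitudes. So the connected algebraic monodromy group of $H$ is normal in $\Sp(H)$. It is nontrivial because the period map is not constant, hence it equals $\Sp(H)$.

Suppose that the algebraic monodromy group of $\cE$ does not contain the unipotent radical of $G$. Since $H$ is absolutely irreducible and $\Sp(H)$ is reductive, some nonzero element of $N/N_0$ then has trivial class in the first cohomology of the local system $H$. As there is no fixed part, the corresponding section is torsion on $Y'$, by the theorem of the fixed part (cf.\ \cite{An}). But it is not torsion at a very general point of $Y$.
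\end{proof}

An algebraic group is {\em sparse} if it has no proper Zariski dense connected complex Lie subgroup. By a theorem of Chevalley, the Lie algebra of such a subgroup contains the derived algebra. Hence $G$, which is perfect, is sparse.

\begin{thm}[{\cite[Thm.~A]{BCFN}}]\label{AS}
Let $P\to Y$ be a principal bundle under a sparse group $G$, with a flat algebraic connection whose Galois group is $G$. Let $X\subseteq P$ be a subvariety and let $\mathcal V$ be an irreducible component of the intersection of $X$ with a horizontal leaf. If
$$\dim X<\dim\mathcal V+\dim G,$$
then the image of $\mathcal V$ in $Y$ is contained in a subvariety over whose smooth part the Galois group is smaller than $G$.
\end{thm}

We use it in the following form.

\begin{cor}\label{isotropic}
Let $e$ and $e^*$ be algebraic sections of $\cE$ and $\cE^\vee$ such that $e^*(\nabla e)=0$ and $e^*|_H\ne0$. Let $\Psi$ be the local map from $Y$ to a fixed vector space $E\oplus E^\vee$ that expresses $(e,e^*)$ in a flat frame. Assume that:
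\begin{enumerate}
\item $\dim Y>\rk\cE$;
\item through a very general point there is no germ of curve on which both $\Psi$ and the moduli map are constant.
\end{enumerate}
Then $\res e\in(N_0)_\C$ at every point.
\end{cor}
\begin{proof}
We work at a very general point $y$. The equation $e^*(\nabla e)=0$ says that the Liouville form of $E\oplus E^\vee$ pulls back to zero under $\Psi$. Hence the image of $d\Psi$ is isotropic and $\rk d\Psi\le\rk\cE$. By (1), the fibre of $\Psi$ through $y$ has positive dimension. By (2) and Proposition \ref{big}, it is not contained in a subvariety with Galois group smaller than $G$.

Let $P$ be the Zariski closure of the flat frame in the frame bundle of $\cE$. It is a principal $G$-bundle. Let $F\colon P\to E\oplus E^\vee$ be the algebraic map sending a frame to the coordinates of $(e,e^*)$. At the point of the flat leaf over $y$, the map $F$ has its generic rank and
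$$\operatorname{Im}dF=\operatorname{Im}d\Psi+\mathfrak g\cdot\Psi(y),$$
where $\mathfrak g$ is the Lie algebra of $G$. At this point the fibre of $F$ has dimension $\dim Y+\dim G-\rk dF$, and it meets the leaf in dimension $\dim Y-\rk d\Psi$. So Theorem \ref{AS} gives $\rk dF=\rk d\Psi$, that is, $\mathfrak g\cdot\Psi(y)\subseteq\operatorname{Im}d\Psi$.

Evaluating the Liouville form, we get $e^*(ue)=0$ for all $u\in\mathfrak g$. If $\res e\notin(N_0)_\C$, then the vectors $ue$ with $u\in\Hom((N/N_0)_\C,H)$ fill up $H$, against the assumption $e^*|_H\ne0$. So the claim holds at very general points, and everywhere by continuity.
\end{proof}

\subsection{Linear systems on curves}
By the Brill--Noether theorem \cite{GH}, a general curve $C$ of genus $g$ has gonality $\ga$, and every divisor $Z$ on it satisfies
\begin{equation}\label{BN}
h^0(Z)\,h^0(K_C-Z)\le g .
\end{equation}
We also need a crude estimate for homology covers.

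\begin{lem}\label{homology}
Let $C$ be a curve of genus $g\ge4$, let $\ell$ be a prime and let $C'\to C$ be the connected \'etale cover with group $(\Z/\ell)^{2g}$. Then $C'$ has gonality $\ge g$.
\end{lem}
\begin{proof}
Assume that $C'$ has a function of degree $d<g$. Its conjugates generate the function field of a curve $X$; let $m$ be the degree of $C'\to X$. The function field of $X$ is generated by functions of degree $d/m$. So the Castelnuovo--Severi inequality gives $g(X)\le(d/m-1)^2$ (see \cite[\S2]{Po}).

The group $(\Z/\ell)^{2g}$ acts on $X$ with kernel of order $\le m$. If $g(X)\ge2$, an abelian group of automorphisms of $X$ has order $\le4g(X)+4$ by \cite{Ml}, whence $4^g\le4d^2$. If $g(X)\le1$, an elementary abelian group of automorphisms has rank $\le3$, whence $2^{2g-3}\le d$. Both are impossible.
\end{proof}

\subsection{Permutation groups}
A permutation group is {\em $t$-homogeneous} if it is transitive on the subsets of cardinality $t$. The next statement is a classical consequence of Fisher's inequality.

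\begin{lem}\label{fisher}
Let a group act $t$-homogeneously on a set of $z$ elements for $t=1,2,3$. Then the orbit of a subset $A$ with $2\le|A|\le z-2$ has at least $2z-2$ members.
\end{lem}
\begin{proof}
Fix an element $o$ and split the orbit into the members that contain $o$ and those that do not. Deleting $o$, we get two nonempty families of nonempty proper subsets of a set of $z-1$ elements. In each family, every element lies in the same number $\rho$ of members and every pair lies in the same number $\lambda<\rho$. So the Gram matrix of the $z-1$ incidence vectors is nonsingular, and each family has at least $z-1$ members.
\end{proof}

\section{Wedge products, divisors and Galois groups}\label{systems}
In this section we work under the following

\begin{assu}\label{assu}
$T$ is a smooth irreducible variety, \'etale over the moduli stack of curves of genus $g\ge4$. We are given a family of smooth connected projective curves $D_t$ over $T$, with families of nonconstant maps $f\colon D_t\to J(C_t)$ and $s\colon D_t\to\pp^1$. The degree of $s$ is $d\le d(g)$.
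\end{assu}

We freely replace $T$ by varieties \'etale over it. The sum $\kappa$ of the values of $f$ on a fibre of $s$ depends only on $t$, since every map $\pp^1\to J$ is constant. Replacing $f$ by $d\cdot f-\kappa$, we assume that $\kappa=0$.

Let $\widetilde D_t\to\pp^1$ be a family of connected Galois covers, with group $\Ga$, that factor through $D_t$. We allow ourselves to enlarge it. Let $Y$ be a small enough $\Ga$-stable open subset of its total space, so that $Y$ is \'etale over $T\times\mathbb A^1$. The $d$ maps $\widetilde D_t\to D_t$ over $\pp^1$ give sections
$$x_1,\dots,x_d\in\cJ(Y),\qquad \sum_j x_j=0,$$
which are permuted transitively by $\Ga$. A prime denotes the derivative along $\partial_s$, so $x_j'$ is a nonzero section of $W$. Since $\widetilde D_t$ is connected, every section $x$ with $x'=0$ is $\Ga$-invariant.

\subsection{The trace relations}
\begin{lem}\label{trace}
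Let $(u_i)$ be a finite family of elements of $\cJ(Y)\otimes\Q$ permuted by $\Ga$. Let $\xi_1,\dots,\xi_k$ be Schiffer vectors at $q_1,\dots,q_k$, at a general point of $Y$. Then
$$\sum_i u_i'\wedge\delta u_i(\xi_1)\wedge\dots\wedge\delta u_i(\xi_k)=0\quad\text{in}\quad \bigwedge^{k+1}\big(W/\langle v(q_1),\dots,v(q_k)\rangle\big).$$
\end{lem}
\begin{proof}
We may assume that the $u_i$ are sections, defined along the whole of $\widetilde D_t$. We may also assume that the images of the $\xi_l$ in $T_tT$ are independent, since otherwise every summand is zero. The preimage of their span in the tangent bundle of the total space is a bundle $\mathcal T$ of rank $k+1$ on $\widetilde D_t$, and $\det\mathcal T^\vee=K_{\widetilde D_t}$.

Let $\eta_0,\dots,\eta_k\in V$ vanish at all the $q_l$. By \S\ref{schiffer}, the map $\zeta\mapsto\delta u_i(\zeta)(\eta_h)$ is a well defined holomorphic section of $\mathcal T^\vee$. The wedge product of these $k+1$ sections is a holomorphic $1$-form on $\widetilde D_t$. The sum over $i$ of these forms is $\Ga$-invariant, so it descends to $\pp^1$ and is zero.
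\end{proof}

\subsection{The divisor $Z$}
Let $U\subset W$ be the span of $x_1',\dots,x_d'$ and let $V_0\subset V$ be its annihilator. Since $\sum x_j'=0$, we have
$$\dim V_0\ge g-d+1\ge2 .$$
Let $Z$ be the base divisor of $V_0$. Enlarging $\widetilde D_t$ and shrinking $Y$, we may assume that $U$ is a subbundle and that $Z$ is supported on disjoint sections $p_a$, which are permuted by $\Ga$. Notice that $v(p_a)\in U$.

\begin{lem}\label{degZ}
One has $\deg Z\le g-1$ and $h^0(Z)\le\sqrt g$.
\end{lem}
\begin{proof}
We have $h^0(K_C-Z)\ge g-d+1$. By \eqref{BN} and the definition of $d(g)$, it follows that $h^0(Z)<g-d+2$. So $h^0(Z)\le h^0(K_C-Z)$, and we conclude by Riemann--Roch and \eqref{BN}.
\end{proof}

Let $L\subset\cJ(Y)\otimes\Q$ be the span of the classes $p_a-p_b$. The next result is the central step.

\begin{prop}\label{key}
For every $y\in Y$ and $\eta\in V_y$, the element $\sum_j\eta(x_j'(y))\,x_j$ of $\cJ(Y)\otimes\C$ belongs to $L\otimes\C$.
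\end{prop}
\begin{proof}
After passing to a variety \'etale over $Y$, we can represent the $x_j$ by nonzero divisors $\Delta_j$ supported on sections. We choose them so that all these sections are disjoint from one another and from $Z$. Let $\omega_j$ be an algebraic family of forms with simple poles and residue divisor $\Delta_j$. Let $\Si$ be the union of the supports of $Z$ and of the $\Delta_j$. Let $N$ be generated by the $\Delta_j$ and the $p_a-p_b$, and let $\cE$ be as in \S\ref{monodromy}. By Lemma \ref{degZ},
$$\rk\cE\le2g+d+(g-2)\le4g-3 .$$

For $\eta\in V/V_0=U^\vee$ and $\eta_0\in V_0$, consider the cotangent vector
$$Q_{\eta,\eta_0}:=\sum_j\eta(x_j')\,\langle\nabla\omega_j,\eta_0\rangle\in T_y^\vee Y .$$
It vanishes on $\partial_s$, because $\eta_0(x_j')=0$. So we may regard it as an element of $H^0(2K_C)$.

Let $q\notin\Si$ be a zero of $\eta_0$. As $q$ is not a base point of $V_0$, we can represent $\eta$ by a form vanishing at $q$. Then Lemma \ref{trace} for $k=1$, evaluated on $\eta\wedge\eta_0$, gives $Q_{\eta,\eta_0}(q)=0$. Thus, for every $q\notin\Si$, the linear form $\eta_0\mapsto Q_{\eta,\eta_0}(q)$ on $V_0$ is a multiple of $\eta_0\mapsto\eta_0(q)$. Hence
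$$Q_{\eta,\eta_0}=\beta_\eta\,\eta_0,$$
where $\beta_\eta$ is a meromorphic $1$-form independent of $\eta_0$. Since $\beta_\eta V_0\subseteq H^0(2K_C)$, the poles of $\beta_\eta$ are bounded by $Z$.

Let $\widehat Y$ be the open set $\eta_0\ne0$ in the total space of $U^\vee\oplus V_0$. Then
$$\dim\widehat Y=(3g-2)+g>\rk\cE .$$
On $\widehat Y$ we have the algebraic sections
$$e:=\Big[\sum_j\eta(x_j')\,\omega_j+\beta_\eta\Big],\qquad e^*:=\langle\,\cdot\,,\eta_0\rangle$$
of $\cE$ and $\cE^\vee$. Let $\xi$ be a Schiffer vector of $\widehat Y$ at a point $q\notin\Si$. Using $\langle\omega_j,\eta_0\rangle=0$ and Lemma \ref{variation}, (2), we get
$$e^*(\nabla_\xi e)=Q_{\eta,\eta_0}(q)-\beta_\eta(q)\eta_0(q)=0 .$$
These vectors span the tangent space of $\widehat Y$, so $e^*(\nabla e)=0$.

We check condition (2) of Corollary \ref{isotropic}. Take a germ through a very general point of $\widehat Y$ on which $t$ and $\Psi$ are constant. The form $\eta_0$ is constant on it, being determined by $e^*|_H$. If $s$ were not constant, we would get $f^*\eta_0=0$ on $D_t$. This is impossible, because $J(C_t)$ is simple and so it is generated by $f(D_t)$. Hence $s$ is constant. Finally, the residues of $e$ along the $\Delta_j$ determine the numbers $\eta(x_j')$, and so they determine $\eta\in U^\vee$. Thus the germ is a point.

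By Corollary \ref{isotropic}, the divisor $\res e=\sum_j\eta(x_j')\Delta_j+\res\beta_\eta$ maps to zero in $\cJ(Y)\otimes\C$. Since $\res\beta_\eta$ is supported on $Z$ and has degree $0$, we are done.
\end{proof}

Let $u=\sum n_ap_a$, with $n_a\in\Q$ and $\sum n_a=0$, and set $w_a:=p_a'\,v(p_a)$. By Lemma \ref{variation}, for a Schiffer vector $\xi$ at a general point $q$ we have
\begin{equation}\label{derivatives}
u'=\sum_a n_aw_a,\qquad \delta u(\xi)\equiv\sum_a n_a\,\dot p_a(\xi)\,v(p_a)\pmod{v(q)} .
\end{equation}
We say that $p_a$ is {\em moving} if $p_a'$ is not identically zero, and we denote the moving points by $p_1,\dots,p_z$.

\begin{cor}\label{support}
\begin{enumerate}
\item Every element of $L$ has a unique expression $\sum n_ap_a$ with $n_a\in\Q$ and $\sum n_a=0$;
\item in $\cJ(Y)\otimes\Q$ one has $x_j=\sum_{a=1}^zn_{ja}p_a$, with $n_{ja}\in\Q$ and $\sum_an_{ja}=0$;
\item $\ga\le z\le g-1$, and $\Ga$ is transitive on $p_1,\dots,p_z$.
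\end{enumerate}
\end{cor}
\begin{proof}
(1) Assume that $\sum n_ap_a=0$ in $L$. For general $q$ we have $v(q)\notin U$, so \eqref{derivatives} gives $\sum n_a\dot p_a(\xi)v(p_a)=0$. By Lemma \ref{variation}, (3), all the $n_a$ are zero.

(2) The subspace $M:=\{c\in\Q^d:\sum c_jx_j\in L\}$ is $\Ga$-stable. By Proposition \ref{key}, $M\otimes\C$ contains all the vectors $(\eta(x_j'))_j$. So for $c\in M^\perp$ the section $\sum c_jx_j$ has zero derivative along $\partial_s$, and therefore it is $\Ga$-invariant.

Splitting the standard basis of $\Q^d=M\oplus M^\perp$, we write $x_j=l_j+\kappa_j$ with $l_j\in L$. The $\kappa_j$ are $\Ga$-invariant and are permuted transitively, so they are all equal. Since $\sum x_j=0$, we get $x_j\in L$.

Write $x_j=\sum n_{ja}p_a$. By (1), the matrix $(n_{ja})$ is $\Ga$-invariant and $\sum_jn_{ja}=0$. If $p_a$ is not moving, then it is fixed by $\Ga$. So $n_{ja}$ is independent of $j$, hence zero.

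(3) Since $x_j'\ne0$, we have $z>0$. The sum of the points in an orbit of moving points gives a nonconstant map from $\pp^1$ to a symmetric product of $C_t$. So the orbit has at least $\ga$ elements. Since $z\le g-1<2\ga$, there is only one orbit.
\end{proof}

\subsection{The action of $\Ga$ on the moving points}
Set $\mathbb K:=\C(Y)$ and
$$R:=\Big\{r\in\mathbb K^z:\sum_{a=1}^zr_aw_a=0\Big\}.$$
The space $R$ is stable under the natural semilinear action of $\Ga$. It contains $\mathbf 1:=(1,\dots,1)$, because $p_1+\dots+p_z$ is parametrized by $\pp^1$. By Riemann--Roch and Lemma \ref{degZ},
$$\dim R=h^0(p_1+\dots+p_z)-1\le\sqrt g-1 .$$
Also by Riemann--Roch, a nonzero vector of $R$ has at least $\ga$ nonzero coordinates.

\begin{lem}\label{relations}
If all but at most two coordinates of $r\in R$ are rational numbers, then $r\in\Q\cdot\mathbf 1$.
\end{lem}
\begin{proof}
Let $R'\subseteq R$ be the span of $\mathbf 1$ and of the conjugates of $r$. It has a basis consisting of $\mathbf 1$ and at most $\sqrt g-2$ conjugates. All the vectors of this basis have rational coordinates outside a set $B$ of indices, where
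$$|B|+2\le2\sqrt g-2<\frac g2+1\le\ga .$$

Fix an index $a$. By transitivity, after conjugating the basis we may assume that $a\notin B$. Delete the coordinates in $B$ and those where $r$ is not rational. These are fewer than $\ga$, so the basis stays linearly independent. Hence the coefficients of $r$ in this basis are rational, and so $r_a\in\Q$.

Thus $r\in\Q^z$. Subtracting a multiple of $\mathbf 1$, we may assume that $\sum r_a=0$. By \eqref{derivatives}, the element $\sum r_ap_a$ of $L$ has zero derivative along $\partial_s$, so it is $\Ga$-invariant. By Corollary \ref{support}, (1) and (3), all the $r_a$ are equal.
\end{proof}

\begin{prop}\label{homogeneous}
The action of $\Ga$ on $p_1,\dots,p_z$ is $t$-homogeneous for $t=1,2,3$.
\end{prop}
\begin{proof}
The case $t=1$ is in Corollary \ref{support}. Let $k\in\{1,2\}$, assume the claim for $t\le k$, and let $\mathcal O$ be an orbit of subsets of cardinality $k+1$ of $\{1,\dots,z\}$. For $A\in\mathcal O$ set
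$$m_{Aa}:=1_A(a)-\frac{k+1}z,\qquad u_A:=\sum_am_{Aa}p_a\in L,$$
where $1_A$ is the characteristic function of $A$.

We apply Lemma \ref{trace} to the family $(u_A)$ and to general points $q_1,\dots,q_k$. Since $\dim V_0\ge2$, the space $U$ injects into $W/\langle v(q_1),\dots,v(q_k)\rangle$. So \eqref{derivatives} turns the lemma into an identity in $\bigwedge^{k+1}U$, which is multilinear in the vectors $(\dot p_a(\xi_l))_a$. By Lemma \ref{variation}, (3), all its coefficients vanish. Thus for every set $B$ of $k$ indices
$$\Big(\sum_a\mu(a,B)\,w_a\Big)\wedge\bigwedge_{b\in B}w_b=0,\qquad\text{where}\quad \mu(a,B):=\sum_{A\in\mathcal O}m_{Aa}\prod_{b\in B}m_{Ab}.$$

The $w_b$ with $b\in B$ are independent, since $k<\ga$. So the rational vector $(\mu(a,B))_a$ becomes an element of $R$ after a change of its coordinates in $B$. By Lemma \ref{relations}, $\mu(a,B)$ is independent of $a\notin B$.

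Now expand the product defining $\mu(a,B)$, for $a\notin B$. By the inductive assumption, the number of members of $\mathcal O$ containing a given set of at most $k$ indices depends only on the size of the set. Hence $\mu(a,B)$ is equal to a constant, plus $1$ if $B\cup\{a\}\in\mathcal O$. So $\mathcal O$ is stable under replacing one element of a subset by another, and therefore it contains all the subsets of cardinality $k+1$.
\end{proof}

\begin{cor}\label{multiple}
There are nonzero integers $m,n$ such that, for general $t$, the image of $f(D_t)$ under multiplication by $m$ is a translate of $nC_t$.
\end{cor}
\begin{proof}
The function $a\mapsto n_{1a}$ is nonzero and has sum zero. It is fixed by a subgroup of $\Ga$ of index
$$d\le g-1\le2\ga-3\le2z-3 .$$
By Proposition \ref{homogeneous} and Lemma \ref{fisher}, every union of its level sets has cardinality $0$, $1$, $z-1$ or $z$. If $z\ge4$, it follows that there are exactly two level sets, one of which is a single point.

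If $z=3$, then $g=4$ and $p_1+p_2+p_3$ moves in a $g^1_3$, which is simply branched. The discriminant double cover of this pencil has positive genus, so it is not dominated by $\pp^1$. Hence $\Ga$ acts as the full symmetric group. As $d\le3$, we reach the same conclusion.

In both cases we get
$$x_1=c\Big(p_a-\frac1z(p_1+\dots+p_z)\Big)$$
for some index $a$ and some $c\in\Q^*$. Since the class of $p_1+\dots+p_z$ does not depend on $s$, this proves the claim. The claim is not affected by the normalization of $f$ made at the beginning of the section.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{main2} and \ref{main3}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\colon D^\nu\to J$ be given by the normalization of $D$, and let $s\colon D^\nu\to\pp^1$ have degree $d\le d(g)$. These data are the generic member of a family over a variety defined over $\overline\Q$. Since $C$ is very general, this variety is smooth over the moduli stack at the given point. Taking a transversal slice through that point, we obtain a family as in Assumption \ref{assu} that contains our data as a fibre.

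The conclusion of Corollary \ref{multiple} is a closed condition on $t$. So the image $mD$ of $D$ under multiplication by $m$ is a translate of $nC$, for some nonzero $m,n$. As $D$ is irreducible, we may cancel common factors, and so assume that $m>0$ is prime to $n$. It remains to show that $m=1$.

The map $C\to nC$ is birational, since no nontrivial translation preserves $C$. So there is a map $\pi\colon D^\nu\to C\subset J$ such that $mf-n\pi$ is constant. On $H_1(D^\nu,\Z)$ this gives $mf_*=n\pi_*$, hence the image of $\pi_*$ lies in $mH_1(C,\Z)$. If a prime $\ell$ divides $m$, then $D^\nu$ dominates the curve $C'$ of Lemma \ref{homology}. Thus $C'$ has gonality $\le d<g$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We have $g-\ga+1=\lfloor g/2\rfloor$, and $\lfloor g/2\rfloor(\lfloor g/2\rfloor+1)>g$ for $g\ge4$. So $\ga\le d(g)$. Since the curves $nC$ have gonality $\ga$, both statements follow from Theorem \ref{main}.
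\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The sets $X_n:=\{a\in J:nC+a\subseteq X\}$ are closed. In case (1), Theorem \ref{main} shows that the countably many closed sets $nC+X_n$ cover a dense open subset of $X$. So one of them is equal to $X$.

Assume now that the connecting gonality of $X$ is $\le d(g)$. The same argument gives $X-X\subseteq nC-nC$ for some $n$, so $\dim(X-X)\le2$. Then $X$ is a surface and $X-x=X-X$ for every $x\in X$. Hence $X$ is a translate of an abelian surface, which is impossible because $J$ is simple. This proves (2).

Finally, for $2\le k\le g$ the Abel--Jacobi map of $C^{(k)}$ is birational onto a $k$-dimensional subvariety of $J$, which is covered by translates of $C$. The last statement follows from (2) and from Theorem \ref{main2}.
\end{proof}

\end{document}
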